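\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{propos}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Lk}{\mathop{\rm link}\nolimits}
\newcommand{\col}{\mathrm{col}}
\newcommand{\CS}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{The number of triangulated manifolds of dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We count triangulated closed $d$-dimensional manifolds, $d\geqslant 4$,
by the number $N$ of their facets. We prove that the number of
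combinatorial types of smooth triangulations equals
$N^{N/((d-1)(d+2))}$ up to a factor exponential in $N$. The same
formula holds for manifolds whose vertex links are polytopal, or
shellable, or belong to any other class of exponential size that
contains the stacked spheres. For coloured triangulations with a
similar condition on the links the answer is $N^{N/(2d)}$. We also show
that a fixed smooth manifold has at most
$C^NN^{2N/((d-2)(d+1)(d+2))}$ smooth triangulations, and we find the
first Betti number mod~$2$ of a typical smoothly triangulated manifold.
Finally, we prove that our exponents are correct for arbitrary
piecewise-linear triangulations in all dimensions if and only if there
are only $N^{o(N)}$ combinatorial spheres in every dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By a {\it combinatorial $d$-manifold} we mean a finite simplicial
complex whose vertex links are piecewise-linear $(d-1)$-spheres. Its
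$d$-simplices are called {\it facets}. A complex $K$ is a {\it smooth
triangulation} of a smooth manifold $X$ if there is a homeomorphism
$f:|K|\to X$ that is smooth on each closed simplex and whose
differential at each point $x$ is injective on the tangent cone of $K$
at $x$. Every closed smooth manifold has a smooth triangulation, and
every such triangulation is a combinatorial
manifold~\cite{Whi40},~\cite{Mun66}. Unless a boundary is mentioned,
manifolds are closed and connected. Complexes are counted up to
isomorphism. Throughout the paper $d\geqslant 4$, and $C$ and $c$ stand
for positive constants independent of the number of facets.

A $d$-manifold with $N$ facets can be assembled by gluing the facets
along a spanning tree of the dual graph and then matching the
$(d-1)N+2$ faces that remain free. So there are at most
$C^NN^{(d-1)N/2}$ such manifolds. Most matchings, however, produce
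singular spaces, and this estimate is very far from the truth.

\begin{question}\label{q1}
For which $\alpha$ does the number of triangulated $d$-manifolds with
at most $N$ facets grow as $N^{\alpha N}$?
\end{question}

\begin{question}\label{q2}
How fast does the number of triangulations with at most $N$ facets grow
for a fixed manifold?
\end{question}

These questions come from the discrete models of quantum
gravity~\cite{ADJ91},~\cite{DuJo95}. M.~Gromov~\cite{Gro00} asked
whether the growth in Question~\ref{q2} is exponential. This is unknown
even for spheres; see~\cite{DuPa26} for recent reformulations in
dimension~$3$. Exponential bounds were obtained by B.~Benedetti and
G.~M.~Ziegler~\cite{BeZi11} for locally constructible spheres, and by
K.~Adiprasito and B.~Benedetti~\cite{AdBe20} for geodesic
triangulations of space forms of bounded geometry.

Question~\ref{q1} has been studied mostly for {\it coloured}
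triangulations, whose definition is recalled in section~2.1.
V.~Rivasseau~\cite{Riv13} bounded the number of coloured spheres.
G.~Chapuy and G.~Perarnau~\cite{ChPe21} proved that $\alpha=1/6$ for
coloured $3$-manifolds. For $d\geqslant 4$ their lower and upper bounds
have different exponents, and they left open the problem of closing the
gap. Their paper is the closest predecessor of ours.

Our main result answers Question~\ref{q1} for smooth triangulations.
Denote by $T_d(N)$ the number of simplicial complexes with at most $N$
facets that are smooth triangulations of smooth $d$-manifolds, and put
$$
\varepsilon_d=\frac1{(d-1)(d+2)}.
$$

\begin{theorem}\label{main}
For all $N\geqslant d+2$ we have
$$
c^NN^{\varepsilon_dN}\leqslant T_d(N)\leqslant C^NN^{\varepsilon_dN}.
$$
\end{theorem}

For example, there are $N^{N/18}e^{O(N)}$ smoothly triangulated
$4$-manifolds. No bound on the degrees of vertices is assumed here.

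The upper bound improves if the first homology group is small. Let
$\beta_i(K)=\dim H_i(K;\Z_2)$, and let $T_d(N,b)$ be the number of
complexes counted by $T_d(N)$ that have $\beta_1\leqslant b$.

\begin{theorem}\label{betti}
There is a constant $C$ depending only on $d$ such that
$$
T_d(N,b)\leqslant C^NN^{k},\qquad\text{where}\quad
k=\frac{2N+d(d-3)(d+2)\,b}{(d-2)(d+1)(d+2)}.
$$
\end{theorem}

\begin{corr}\label{fixed}
For every smooth $d$-manifold $X$ there is a constant $C_X$ such that
$X$ has at most
$$
C_X^N\,N^{2N/((d-2)(d+1)(d+2))}
$$
smooth triangulations with at most $N$ facets.
\end{corr}

\begin{corr}\label{typical}
All but a fraction $2^{-N}$ of the complexes counted by $T_d(N)$ have
$\beta_1=\varepsilon_dN+O(N/\log N)$.
\end{corr}

Corollary~\ref{fixed} does not answer Gromov's question, since the
bound is still superexponential. Its exponent is $1/30$ for $d=4$ and
decreases as $2/d^3$. We know of no earlier bound for smooth
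triangulations, even of the sphere, whose exponent tends to zero with
the dimension.

The upper bounds use smoothness only through the vertex links. We shall
say that a class $\CS$ of $(d-1)$-spheres is {\it small} if for some
$A$ and all $m$ it has at most $A^m$ members with $m$ facets. The
classes of polytopal, shellable, and locally constructible spheres are
small~\cite{BeZi11}. They all contain the stacked spheres. The coloured
counterparts of stacked spheres are the melonic spheres (see
section~2.1).

\begin{theorem}\label{classes}
\textnormal{1)} Let $\CS$ be a small class of combinatorial
$(d-1)$-spheres that contains all stacked spheres. Then the number of
combinatorial $d$-manifolds with at most $N$ facets and with all vertex
links in $\CS$ is $N^{\varepsilon_dN}e^{O(N)}$.

\textnormal{2)} Let $\CS$ be a small class of coloured $(d-1)$-spheres
that contains all melonic spheres. Then the number of coloured
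$d$-manifolds with at most $N$ facets and with all vertex links in
$\CS$ is $N^{N/(2d)}e^{O(N)}$.
\end{theorem}

We are not able to drop the condition on the links. Thus for arbitrary
piecewise-linear triangulations Question~\ref{q1} remains open.
However, we can show that dropping the condition is exactly as hard as
a weak form of Gromov's question. For a counting function $M(N)$ we
call $\limsup\,\log M(N)/(N\log N)$ its {\it exponent}. Let $\alpha_d$
and $\alpha_d^{\col}$ be the exponents for all combinatorial and all
coloured $d$-manifolds with at most $N$ facets. Let $\sigma_m$ and
$\sigma_m^{\col}$ be the corresponding exponents for piecewise-linear
$m$-spheres.

\begin{theorem}\label{equiv}
The following assertions are equivalent.

\textnormal{1)} $\sigma_m=0$ for all $m$.

\textnormal{2)} $\alpha_d=\varepsilon_d$ for all $d\geqslant 4$.

\textnormal{3)} $\liminf_{d\to\infty}d\,\alpha_d=0$.

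\textnormal{4)} $\alpha_d^{\col}=1/(2d)$ for all $d\geqslant 4$.

\textnormal{5)} $\liminf_{d\to\infty}\alpha_d^{\col}=0$.
\end{theorem}

In \S 2 we describe a manifold by the set of its vertex links together
with a pairing of the vertices of these links and isomorphisms between
the stars of paired vertices. Gluing data of this form are used by
A.~A.~Gaifullin~\cite{Gai08} in the problem of existence of a manifold
with given links. We record them by involutions, as in the theory of
crystallizations~\cite{FGG86}. It turns out that a small part of the
pairing determines the rest. The size of this part is measured by a
number $\kappa(K)$, which is bounded by counting critical points of an
ordering of the vertices. The principle that few critical cells give a
short description of a triangulation is due to
B.~Benedetti~\cite{Ben12}.

In \S 3 we bound $\kappa(K)$ sharply in terms of the number of facets.
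In the simplicial case we rely on an inequality of
S.~Murai~\cite{Mur15} and on the lower bound theorem. For
Theorem~\ref{betti} we also need the $g$-theorem. In the coloured case
the proof is elementary.

In \S 4 we construct enough manifolds to match these bounds. They arise
from one sphere by adding handles, as in the work of
D.~Walkup~\cite{Wal70}, along a large set of matchings between two
fixed families of facets. We also prove that the resulting simplicial
complexes are smooth triangulations. The theorems stated above are
deduced in~\S 5.

\section{Reconstruction of a manifold from the links of its vertices}

\subsection{Basic definitions}
We need complexes in which two simplices may have several common faces.
A {\it simplicial cell complex} is obtained from finitely many disjoint
simplices by identifying faces along affine isomorphisms, in such a way
that each simplex remains embedded. The link of a vertex $v$ has one
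cell for each cell of positive dimension containing $v$. In particular,
the vertices of $\Lk v$ correspond to the edges at $v$. A {\it cell
$d$-manifold} is a connected simplicial cell complex whose vertex links
are piecewise-linear $(d-1)$-spheres. Its $(d-1)$-cells are called {\it
ridges}, and $f_i$ denotes the number of its $i$-cells. In a cell
manifold any two facets containing a given cell are joined by a chain
of facets in which consecutive members share a ridge containing this
cell.

A {\it coloured $d$-manifold} is a cell $d$-manifold whose vertices are
painted in $d+1$ colours so that the ends of every edge have different
colours. Its vertex links are coloured $(d-1)$-spheres; classes of such
spheres are considered up to renaming the colours. A colouring is
determined by its restriction to one facet. Hence a cell manifold has
at most $(d+1)!$ colourings, and we may forget the colours when we
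count.

A {\it stacked $m$-ball} is a simplicial complex built from an
$m$-simplex by repeatedly attaching to a boundary $(m-1)$-face a new
$m$-simplex with one new vertex. Its dual graph is a tree, and the
construction can be started from any of its $m$-simplices. A {\it
stacked sphere} is the boundary of a stacked ball. The {\it double} of
a ball is the union of two copies of it along their boundary. The {\it
connected sum} of two coloured spheres is formed by deleting an open
facet from each and gluing the boundaries so as to preserve the
colours. We call a coloured sphere {\it melonic} if it is an iterated
connected sum of doubles of coloured stacked balls.

\subsection{Flags}
Let $K$ be a cell $d$-manifold. A {\it flag} is a facet $\sigma$
together with an ordering $(v_0,\ldots,v_d)$ of its vertices. On the
set $\Omega$ of flags we have involutions $s_1,\ldots,s_d$ and $r$. The
involution $s_i$ interchanges $v_{i-1}$ and $v_i$. The involution $r$
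replaces $\sigma$ by its neighbour across the ridge opposite to $v_d$
and keeps $v_0,\ldots,v_{d-1}$ in their places. We have
\begin{equation}\label{rel}
s_1r=rs_1,\qquad s_1s_i=s_is_1\quad(i\geqslant 3),\qquad
s_1=s_2s_1s_2s_1s_2.
\end{equation}
These involutions determine $K$. Indeed, they list the facets and the
gluings along ridges, and all other identifications follow from these
gluings.

The flags with a given vertex $v_0$ form one orbit of the group
$\langle s_2,\ldots,s_d,r\rangle$. This orbit, with these involutions,
is the set of flags of $\Lk v_0$. Thus to know the links of all
vertices is the same as to know all the involutions except $s_1$.

We say that a flag {\it belongs} to the edge of $\sigma$ that joins
$v_0$ and $v_1$. The flags belonging to a given edge form one orbit of
the group $\langle s_1,s_3,\ldots,s_d,r\rangle$.

\subsection{Generating sets of edges}
\begin{definition}
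A set of edges of $K$ is {\it closed} if, together with any two sides
of a $2$-cell, it contains the third side. A set of edges $P$ is {\it
generating} if the only closed set containing $P$ is the set of all
edges. We put
$$
\kappa(K)=\min_P\,(|P|-f_0+1),
$$
where $P$ runs over the generating sets.
\end{definition}

If $P$ is generating, then every edge is homotopic, with fixed ends, to
a path in $P$. Hence $P$ is a connected graph containing all vertices,
and its fundamental group maps onto that of $K$. In particular,
\begin{equation}\label{b1}
\beta_1(K)\leqslant\kappa(K).
\end{equation}

\begin{propos}\label{unique}
Let $K$ and $K'$ be cell $d$-manifolds whose sets of flags are
identified so that the involutions $s_2,\ldots,s_d,r$ are the same for
both. Let $P$ be a generating set for $K$. Suppose that for each edge
in $P$ the involutions $s_1$ and $s_1'$ agree on at least one flag
belonging to this edge. Then $s_1=s_1'$, and so $K\cong K'$.
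\end{propos}
\begin{proof}
Let $\Omega_0$ be the set of flags on which $s_1$ and $s_1'$ agree. It
is invariant under $s_1$, since both maps are involutions.
By~\eqref{rel} it is also invariant under $s_3,\ldots,s_d,r$. Therefore
$\Omega_0$ consists of all flags belonging to the edges in some set
$P_0\supset P$ of edges of $K$.

Consider a $2$-cell $abc$ of $K$ whose sides $ac$ and $cb$ lie in
$P_0$. Choose a facet containing it and a flag $\omega=(a,b,c,\ldots)$
of this facet. The word $s_2s_1s_2s_1s_2$ acts on $\omega$ by the steps
$$
(a,b,c)\mapsto(a,c,b)\mapsto(c,a,b)\mapsto(c,b,a)\mapsto(b,c,a)
\mapsto(b,a,c).
$$
Here $s_1$ is applied only to flags belonging to $ac$ and to $cb$. So
the result does not change when $s_1$ is replaced by $s_1'$. The last
relation in~\eqref{rel}, for $K$ and for $K'$, now gives
$s_1\omega=s_1'\omega$. Thus $ab\in P_0$. The set $P_0$ is closed and
hence contains all edges.
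\end{proof}

\subsection{Counting}
\begin{propos}\label{count}
Let $A\geqslant 1$ and $\sigma\geqslant 0$. Suppose that for each $m$ a
class $\CS$ has at most $A^mm^{\sigma m}$ members with $m$ facets. Then
for every real $k$ the number of cell $d$-manifolds $K$ with at most
$N$ facets, with all vertex links in $\CS$, and with
$\kappa(K)\leqslant k$ does not exceed
$$
C^NN^{k+(d+1)\sigma N},
$$
where $C$ depends only on $d$ and $A$.
\end{propos}
\begin{proof}
For each isomorphism class in $\CS$ we fix a representative and number
its flags. Given $K$, we identify each vertex link with its
representative. Choose a generating set $P$ with
$|P|-f_0+1=\kappa=\kappa(K)$ and a rooted spanning tree $Q\subset P$.

For each edge of $Q$ choose a flag $\omega$ belonging to it whose first
vertex is the end nearer to the root. Call $\omega$ {\it outgoing} and
$s_1\omega$ {\it incoming}. For each of the $\kappa$ edges of
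$P\setminus Q$ choose a flag $\omega$ belonging to it and call both
$\omega$ and $s_1\omega$ {\it free}. Now list the vertices as
$u_1,u_2,\ldots$ in the following order. First comes the root $u_1$,
then its children in the order of the outgoing flags in $\Lk u_1$, then
the children of $u_2$ in the order of the outgoing flags in $\Lk u_2$,
and so on. Order all flags by their first vertex and then by their
number in its link. With this order $s_1$ takes the $j$th outgoing flag
to the unique incoming flag in $\Lk u_{j+1}$.

By Proposition~\ref{unique}, the manifold $K$ is determined by the
following data.

1) The sequence $\Lk u_1,\Lk u_2,\ldots$. Each link has at most $N$
facets, and together they have at most $(d+1)N$ facets. There are at
most $2^{(d+1)N}$ possibilities for the sequence of their sizes, and
hence at most $(2AN^{\sigma})^{(d+1)N}$ possibilities for the sequence
of links.

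2) The sets of outgoing, incoming, and free flags. Since
$|\Omega|\leqslant(d+1)!\,N$, there are at most $4^{(d+1)!N}$
possibilities.

3) The pairing of the $2\kappa$ free flags. Since
$2\kappa\leqslant(d+1)!\,N$, the number of pairings is at most
$((d+1)!\,N)^{\kappa}\leqslant C^NN^k$.

The product of these three numbers gives the required bound.
\end{proof}

\section{Generating sets and face numbers}

In this section $N$ is the exact number of facets of $K$.

\subsection{Orderings of vertices}
Suppose the vertices of a cell manifold $K$ are linearly ordered. The
{\it lower link} of a vertex $v$ is the subcomplex of $\Lk v$ formed by
the cells all of whose vertices correspond to edges from $v$ to earlier
vertices. Let $c(v)$ be the number of its connected components;
$c(v)=0$ if it is empty.

\begin{propos}\label{morse}
For every ordering of the vertices we have
\begin{equation}\label{mu}
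\kappa(K)\leqslant 1+\sum_v\,(c(v)-1).
\end{equation}
\end{propos}
\begin{proof}
For each vertex $v$ choose one vertex in each component of its lower
link, and include the corresponding edge of $K$ in $P$. Then
$|P|=\sum c(v)$. Let $P_0\supset P$ be a closed set. We show by
induction on $v$ that $P_0$ contains all edges from $v$ to earlier
vertices. An edge of the lower link of $v$ corresponds to a $2$-cell
$vuw$, whose side $uw$ lies in $P_0$ by the inductive hypothesis. Hence
the side $vu$ lies in $P_0$ if and only if the side $vw$ does. So
membership in $P_0$ is constant on each component of the lower link,
and the claim follows. Thus $P$ is generating.
\end{proof}

\subsection{Combinatorial manifolds}
For a combinatorial $d$-manifold $K$ we use the standard notation
\begin{align*}
g_2&=h_2-h_1=f_1-(d+1)f_0+\binom{d+2}2,\\
g_3&=h_3-h_2=f_2-df_1+\binom{d+1}2f_0-\binom{d+2}3.
\end{align*}
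For a $(d-1)$-sphere $L$ we have accordingly
$g_2(L)=f_1(L)-df_0(L)+\binom{d+1}2$. We shall need four known
results.

\smallskip
(A) {\it The average of the right-hand side of~\eqref{mu} over all
orderings of the vertices of $K$ is at most $g_2/\binom{d+2}2$.} This
is Murai's inequality $g_2\geqslant\binom{d+2}2(\mu_1-\mu_0+1)$, valid
for normal pseudo-manifolds of dimension at least $3$;
see~\cite{Mur15}, and~\cite{MuNo17} for its formulation in terms of
orderings.

\smallskip
(B) {\it A combinatorial $(d-1)$-sphere $L$ has at least
$(d-1)f_0(L)-(d+1)(d-2)$ facets.} This is the lower bound
theorem~\cite{Bar73},~\cite{Kal87}.

\smallskip
(C) {\it The $h$-vector of a combinatorial sphere is symmetric and
unimodal.} Unimodality is part of the
$g$-theorem~\cite{Adi18},~\cite{PaPe20},~\cite{KaXi23}.

\smallskip
(D) {\it For a combinatorial $d$-manifold with $d\geqslant 4$ we have}
$$
h_2-\binom{d+1}2\beta_1\leqslant h_3-\binom{d+1}3(\beta_2-\beta_1).
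$$
This is the inequality $h_2''\leqslant h_3''$ of the $g$-theorem for
manifolds. The numbers $h_i''$ form the Hilbert function of a
Gorenstein algebra~\cite{NoSw09}, which has the Lefschetz property in
characteristic~$2$ for generic parameters~\cite{APP21},~\cite{KaXi23}.

\smallskip
Results (C) and (D) are used only for Theorem~\ref{betti} and its
corollaries.

\begin{propos}\label{simp}
Let $K$ be a combinatorial $d$-manifold with $N$ facets, and let
$\kappa=\kappa(K)$. Then
\begin{align}
N&\geqslant(d-1)(d+2)(\kappa-1),\label{in1}\\
N&\geqslant(d-1)(d+2)(\kappa-1)
+\tfrac12\,d(d-3)(d+2)(\kappa-\beta_1).\label{in2}
\end{align}
\end{propos}
\begin{proof}
By Proposition~\ref{morse} and (A), $g_2\geqslant\binom{d+2}2\kappa$.
Equivalently,
$$
f_1\geqslant(d+1)f_0+\binom{d+2}2(\kappa-1).
$$
Write the number of facets of $\Lk v$ as
$(d-1)f_0(\Lk v)-(d+1)(d-2)+e(v)$. The links have $(d+1)N$ facets and
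$2f_1$ vertices in total. Therefore
\begin{equation}\label{sum}
\begin{split}
(d+1)N&=2(d-1)f_1-(d+1)(d-2)f_0+\sum_ve(v)\\
&\geqslant(d+1)\bigl((d-1)(d+2)(\kappa-1)+df_0\bigr)+\sum_ve(v).
\end{split}
\end{equation}
By (B) all $e(v)$ are nonnegative. This proves~\eqref{in1}.

Let $L=\Lk v$. The number of facets of $L$ is $h_0(L)+\cdots+h_d(L)$.
By (C) it is at least
$$
2+2h_1(L)+(d-3)h_2(L)=2+(d-1)h_1(L)+(d-3)g_2(L).
$$
Since $h_1(L)=f_0(L)-d$, this means that $e(v)\geqslant(d-3)g_2(L)$.
Further,
$$
\sum_vg_2(\Lk v)=3f_2-2df_1+\binom{d+1}2f_0=3g_3+dg_2.
$$
It follows from (D) that $g_3\geqslant-\binom{d+2}3\beta_1$. As
$3\binom{d+2}3=d\binom{d+2}2$, we obtain
$$
\sum_ve(v)\geqslant d(d-3)\binom{d+2}2(\kappa-\beta_1).
$$
Substituting this in~\eqref{sum} gives~\eqref{in2}.
\end{proof}

\subsection{Coloured manifolds}
On an oriented coloured manifold each facet has a sign, which compares
the orientation with the order of the colours. Facets with a common
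ridge have opposite signs. The next inequality is known; we include a
short proof.

\begin{propos}\label{collink}
A coloured $(d-1)$-sphere with $m$ vertices has at least $2(m-d+1)$
facets.
\end{propos}
\begin{proof}
For a vertex $u$ let $\chi_u$ be the indicator function of the set of
facets containing $u$. Suppose that $\sum a_u\chi_u=0$. Comparing the
values on adjacent facets, we see that $a_u$ depends only on the colour
of $u$. The $d$ resulting numbers have zero sum. Hence the functions
$\chi_u$ span a space $E$ of dimension $m-d+1$.

On the space of all real functions on facets consider the nondegenerate
form $\sum_{\tau}\mathop{\rm sign}(\tau)\varphi(\tau)\psi(\tau)$. Given
vertices $u$ and $w$, choose a colour that neither of them has.
Crossing the ridge opposite to this colour is a sign-reversing
involution on the set of facets that contain both $u$ and $w$. So the
form vanishes on the pair $(\chi_u,\chi_w)$. Thus $E$ is totally
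isotropic, and its dimension is at most half the number of facets.
\end{proof}

\begin{propos}\label{colour}
For a coloured $d$-manifold $K$ with $N$ facets we have
$N\geqslant 2d\,(\kappa(K)-1)$.
\end{propos}
\begin{proof}
Fix two colours $i$ and $j$. Let $n_i$ and $n_j$ be the numbers of
vertices of these colours, and let $n_{ij}$ be the number of edges
between them. Order the vertices colour by colour, starting with $i$
and then $j$. For vertices of colour $i$ we have $c(v)=0$. The sum of
$c(v)$ over the vertices of colour $j$ is $n_{ij}$.

For any other vertex $v$ the lower link is the subcomplex of $\Lk v$
spanned by a set of at least two colours. It is the union of one
nonempty face from each facet of $\Lk v$, and the faces coming from
adjacent facets have a common vertex. Hence $c(v)=1$. By
Proposition~\ref{morse}, $\kappa-1\leqslant n_{ij}-n_i-n_j$. Summing
over all pairs of colours, we get
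$$
f_1\geqslant df_0+\binom{d+1}2(\kappa-1).
$$
Now we apply Proposition~\ref{collink} to all vertex links and obtain
$$
(d+1)N\geqslant 4f_1-2(d-1)f_0\geqslant 2d(d+1)(\kappa-1)+2(d+1)f_0.
$$
The assertion follows.
\end{proof}

\section{Main construction}

Inequality~\eqref{sum} shows what the extremal manifolds must look
like. Their links should have as few facets as stacked spheres, and the
number of their vertices should be negligible in comparison with $N$.

\subsection{Stacked handlebodies}
Recall that a {\it clique complex} is a simplicial complex in which
every set of pairwise adjacent vertices spans a simplex.

\begin{definition}
A {\it stacked handlebody} is a connected clique complex in which the
star of every vertex is a stacked $(d+1)$-ball.
\end{definition}

The vertex links of a stacked handlebody $H$ are stacked $d$-balls. So
$H$ is a manifold with boundary, and the vertex links of $\partial H$
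are stacked spheres. All vertices of a stacked $d$-ball lie on its
boundary. Therefore all vertices and edges of $H$ lie in $\partial H$.
It follows that $\partial H$ is connected and that $\partial H$
determines $H$.

Distances between vertices will be measured in the graph of edges.

\begin{propos}\label{handle}
Let $F$ and $F'$ be facets of the boundary of a stacked handlebody $H$.
Suppose that every vertex of $F$ is at distance at least $4$ from every
vertex of $F'$. Then identifying $F$ with $F'$ along any bijection of
their vertices gives a stacked handlebody.
\end{propos}
\begin{proof}
Consider a set of pairwise adjacent vertices of the quotient that is
not contained in the image of $F$. Its vertices outside this image are
pairwise adjacent in $H$. They cannot have neighbours both in $F$ and
in $F'$, since this would give a path of length at most $3$ from $F$ to
$F'$. So the set lifts, in a unique way, to a set of pairwise adjacent
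vertices of $H$, that is, to a simplex. Besides, no simplex of $H$
meets both $F$ and $F'$. Hence the quotient is a simplicial complex,
and it is a clique complex.

The star of any vertex of $H$ meets at most one of $F$ and $F'$, so it
embeds in the quotient. If $x\in F$ is identified with $x'\in F'$, then
the stars of $x$ and $x'$ are disjoint in $H$. The star of the new
vertex is obtained by gluing these two stacked balls along a boundary
$d$-face, and so it is a stacked ball. The stars of the other vertices
do not change.
\end{proof}

\subsection{Matchings of facets}
\begin{propos}\label{many}
For all $N\geqslant d+2$ there are at least $c^NN^{\varepsilon_dN}$
pairwise nonisomorphic boundaries of stacked handlebodies with at most
$N$ facets.
\end{propos}
\begin{proof}
Let $q$ be a large even number and let $n=(d+1)q$. We write $[a,b]$ for
the set of integers from $a$ to $b$. Let $B$ be the stacked ball with
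the $(d+1)$-simplices $[i,i+d+1]$, $0\leqslant i\leqslant n-d-1$. It is
a stacked handlebody, its vertices have degree at most $2d+2$, and its
boundary has $d(n-d)+2$ facets.

Denote by $U_1,\ldots,U_q$ the translates of the two sets
$$
[0,d+1]\setminus\{d\},\qquad [d,2d+1]\setminus\{d+1\}
$$
by the numbers $(2d+2)s$, $0\leqslant s<q/2$, and put $D_i=U_i+1$. Each
of these sets lies in exactly one $(d+1)$-simplex, so it is a facet of
$\partial B$. The sets $U_i$ are pairwise disjoint, and so are the sets
$D_i$. All $2q$ sets are distinct, because their least elements are
distinct.

We shall glue facets $U_i$ to facets $D_j$ one pair at a time, always
by the increasing bijection. The {\it weight} of a vertex of the
current complex is the number of its preimages in $B$. Call a vertex
{\it heavy} if its weight exceeds $q^{1/4}$. Call a pair $(U_i,D_j)$
{\it admissible} if neither facet has been used, neither contains a
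heavy vertex, and they are at distance at least $4$. We glue admissible
pairs only. By Proposition~\ref{handle} the current complex is always a
stacked handlebody. Moreover, it has the following two properties.

1) Every vertex has weight at most $2q^{1/4}$, and hence degree
$O(q^{1/4})$.

2) Every vertex lies in at most one unused facet $U_i$ and in at most
one unused facet $D_j$. Indeed, when $x\in U_i$ is glued to
$x'\in D_j$, the new vertex can inherit an unused facet of the first
family only from $x'$, and an unused facet of the second family only
from $x$.

There are $O(q^{3/4})$ heavy vertices. By~1), there are $O(q^{3/4})$
vertices within distance $3$ of a given facet. So by~2), after $t$
gluings the number of admissible pairs is at least
$(q-t-O(q^{3/4}))^2$, provided that $q-t\geqslant q^{4/5}$. For large
$q$ this is at least $(q-t)^2/4$. We perform $k=q-\lceil q^{4/5}\rceil$
gluings. Each set of $k$ pairs arises from at most $k!$ sequences.
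Therefore the number of distinct sets of pairs that we obtain is at
least
$$
\frac1{4^k\,k!}\left(\frac{q!}{(q-k)!}\right)^2
\geqslant\frac{q!}{4^q\,((q-k)!)^2}\geqslant q^qe^{-O(q)}.
$$

Let us see how many of these sets can give a handlebody isomorphic to a
fixed complex $H$. Such a set, with a choice of isomorphism, yields a
simplicial map $B\to H$ that is bijective on $(d+1)$-simplices. This
map is determined by its restriction to the simplex $[0,d+1]$, because
a $d$-face of $H$ lies in at most two $(d+1)$-simplices. In turn the
map determines the set: it consists of the pairs $(U_i,D_j)$ with equal
images. So each $H$ occurs at most $(d+2)!\,n$ times. Since
$\partial H$ determines $H$, we have obtained at least $q^qe^{-O(q)}$
pairwise nonisomorphic boundaries.

The number of facets in each of them is
$$
d(n-d)+2-2k=(d-1)(d+2)q+O(q^{4/5}).
$$
For large $N$ we can choose an even $q=\varepsilon_dN-O(N^{4/5})$ for
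which this number is at most $N$. Then
$q^q\geqslant N^{\varepsilon_dN}e^{-O(N)}$. For the remaining finitely
many $N$ it suffices to take the boundary of a simplex and to decrease
$c$.
\end{proof}

\subsection{Smoothing}
To prove that these manifolds are smooth triangulations we give every
stacked handlebody a projective structure with locally convex boundary.
We use the Tits representation of a free product of groups of order
$2$. The property of it that we need is easy to verify directly.

Let $S$ be a stacked $(d+1)$-ball. To each vertex $u$ assign a vector
$x_u\in\R^{d+2}$ so that the vectors of one $(d+1)$-simplex form a
basis and
\begin{equation}\label{tits}
x_a+x_b=2\sum_{u\in F}x_u
\end{equation}
for any two $(d+1)$-simplices $F\cup\{a\}$ and $F\cup\{b\}$ with a
common $d$-face $F$. Adding the simplices one by one, we see that such
vectors exist and are unique up to a linear automorphism, and that the
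vectors of every $(d+1)$-simplex form a basis. Define a map $p$ from
$|S|$ to the sphere $S^{d+1}$ of rays in $\R^{d+2}$ by sending the
point with barycentric coordinates $t_u$ to the ray through
$\sum t_ux_u$.

\begin{propos}\label{convex}
The map $p$ is a homeomorphism of $|S|$ onto a convex polytope.
\end{propos}
\begin{proof}
Let $\sigma_0=F\cup\{a_0\}$ be a $(d+1)$-simplex. Let $\ell$ be the
linear form that vanishes on the vectors of $F$ and equals $1$ on
$x_{a_0}$; we write $\ell(u)$ for $\ell(x_u)$. Consider a path
$\sigma_0,\sigma_1,\ldots$ in the dual tree that never goes back and
does not cross $F$. Let $a_i$ be the vertex of $\sigma_i$ that is not
in $\sigma_{i-1}$. We claim that $\ell(a_i)\geqslant 1$ and
$0\leqslant\ell(u)\leqslant\ell(a_i)$ for all $u\in\sigma_i$. This is
clear for $i=0$. The simplex $\sigma_{i+1}$ is obtained from $\sigma_i$
by replacing some vertex $w\ne a_i$ with $a_{i+1}$. By~\eqref{tits},
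$$
\ell(a_{i+1})\geqslant 2\ell(a_i)-\ell(w)\geqslant\ell(a_i),
$$
which proves the claim. Thus, in all simplices on the same side of $F$
as $\sigma_0$, the form $\ell$ is positive on every vertex outside $F$.

Now let $\sigma$ and $\tau$ be distinct $(d+1)$-simplices, and let $F$
be the first face crossed on the way from $\sigma$ to $\tau$. Take the
form $\ell$ corresponding to the side of $F$ that contains $\tau$.
By~\eqref{tits} it is nonpositive on $p(\sigma)$. It is nonnegative on
$p(\tau)$ and vanishes there only on $p(\tau\cap F)$. Hence
$p(\sigma)\cap p(\tau)=p(\sigma\cap\tau)$, and $p$ is an embedding.

Finally, let $R$ be the intersection of the hemispheres
$\ell\geqslant 0$ corresponding to all boundary $d$-faces of $S$. Then
$p(|S|)\subset R$ and $p(|\partial S|)\subset\partial R$. The
intersection of $p(|S|)$ with the interior of $R$ is nonempty and
closed in this interior. By invariance of domain it is also open. So
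$p(|S|)=R$.
\end{proof}

The passage from local convexity to a smooth structure is a variant of
the method of transverse fields~\cite{Whi61}.

\begin{propos}\label{smooth}
The boundary $K$ of a stacked handlebody $H$ is a smooth triangulation
of a smooth manifold.
\end{propos}
\begin{proof}
Apply Proposition~\ref{convex} to the star of each vertex of $H$ and
restrict the resulting map to the open star. We obtain charts covering
$|H|$. Two charts overlap along the open star of an edge. The
$(d+1)$-simplices containing this edge are connected in the dual graph,
and both systems of vectors satisfy~\eqref{tits}. So on these simplices
they differ by a single linear automorphism. Thus the transition maps
are projective. The interior of $H$ becomes a smooth manifold, and near
each point $x\in|K|$ the space $|H|$ is modelled on a convex polytope.
Denote its tangent cone at $x$ by $T_x$.

In each chart take a smooth vector field directed towards an interior
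point of the polytope. Combine these fields by a smooth partition of
unity. Since the cones $T_x$ are convex, we get a smooth field $\xi$ on
$|H|$ such that $\xi(x)$ is an interior vector of $T_x$ for every
$x\in|K|$. Its flow $\varphi_t$ is defined for all $t\geqslant 0$ and
takes $|H|$ into the interior for $t>0$. Consequently the map
$(x,t)\mapsto\varphi_t(x)$ is injective on $|K|\times(0,\infty)$. By
invariance of domain it is a homeomorphism onto an open subset $W$ of
the interior of $H$. Let $\pi:W\to|K|$ be the projection along the
trajectories.

Every sufficiently small smooth disc in $W$ transverse to $\xi$ is
mapped by $\pi$ homeomorphically onto an open subset of $|K|$. The
transition maps between such discs are holonomy maps of the flow, so
they are smooth. We have obtained a smooth manifold $X$ with underlying
space $|K|$ for which $\pi$ is a submersion.

The identity map $|K|\to X$ equals $\pi\circ\varphi_1$. Hence it is
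smooth on each simplex. Up to a linear isomorphism, its differential at
$x$ is the projection of $\partial T_x$ along $\xi(x)$. If
$y\in\partial T_x$, then $y+t\xi(x)$ is an interior vector of $T_x$ for
all $t>0$. So this projection is injective, as required.
\end{proof}

\subsection{The coloured case}
Here the construction is simpler, because multiple edges are allowed.
Compare the lower bound in~\cite{ChPe21}; we give a construction in
which the links are evident.

\begin{propos}\label{manycol}
For all $N\geqslant 2$ there are at least $c^NN^{N/(2d)}$ pairwise
nonisomorphic orientable coloured $d$-manifolds with at most $N$ facets
whose vertex links are melonic.
\end{propos}
\begin{proof}
Let $q$ be large and let $n=(d+1)q+1$. Consider the stacked $d$-ball
with the facets $[i,i+d]$, $0\leqslant i\leqslant n-d$, and paint each
vertex by its residue modulo $d+1$. Let $S$ be the double of this ball.
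Its vertex links are doubles of stacked balls. Orient $S$, and denote
the two copies of $[i,i+d]$ by $F_i^+$ and $F_i^-$ according to their
signs. The neighbours of $F_i^{\pm}$ are $F_{i-1}^{\mp}$, $F_i^{\mp}$,
and $F_{i+1}^{\mp}$, whenever these exist. Put
$$
U_j=F^+_{(d+1)(j-1)},\qquad D_j=F^-_{(d+1)(j-1)+2},\qquad
j=1,\ldots,q.
$$
The facets $U_j$ are pairwise disjoint, and so are the facets $D_j$.
The lower indices of any two of these $2q$ facets differ by at least
$2$. Hence no two of them are neighbours, and the set $S_0$ of all
other facets is connected in the dual graph.

For $i=1,2,\ldots,q-d-1$ in turn, choose an unused facet $D_j$ that has
no common vertex with $U_i$ in the current complex. Delete the
interiors of $U_i$ and $D_j$ and glue their boundaries preserving the
colours. The link of each new vertex is the connected sum of the links
of two distinct old vertices, and the other links do not change. So we
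again have a coloured manifold with melonic links. It is orientable
because $U_i$ and $D_j$ have opposite signs.

As in the proof of Proposition~\ref{many}, each vertex lies in at most
one unused facet of each family. So at every step at most $d+1$ of the
unused facets $D_j$ are forbidden, and we obtain at least $(q-d-1)!$
matchings. Each resulting manifold has $2dq+6$ facets.

Suppose a matching gives a manifold isomorphic to a fixed coloured
manifold $K$. The induced map from $S_0$ to the set of facets of $K$ is
determined by the image of one facet. It determines the matching, since
$U_i$ is glued to $D_j$ exactly when their neighbours opposite to the
colour $0$ become neighbours opposite to this colour in $K$. Thus each
$K$ occurs at most $2dq+6$ times. For large $N$ we take
$q=\lfloor(N-6)/(2d)\rfloor$. For the remaining $N$ we take the double
of a simplex and decrease $c$.
\end{proof}

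\section{Proofs of the main results}

\subsection{Small classes of links}
\begin{proof}[Proof of Theorem~\ref{classes}]
By~\eqref{in1}, a combinatorial $d$-manifold with at most $N$ facets
has $\kappa\leqslant\varepsilon_dN+1$. By Proposition~\ref{colour}, a
coloured one has $\kappa\leqslant N/(2d)+1$. So the upper bounds follow
from Proposition~\ref{count} with $\sigma=0$. The lower bounds are
Propositions~\ref{many} and~\ref{manycol}.
\end{proof}

\subsection{Smooth triangulations}
Let $f:|K|\to X$ be a smooth triangulation and let $v$ be a vertex of
$K$. The differential of $f$ at $v$ is injective and is linear on the
cone over each simplex of $\Lk v$. Therefore it induces an embedding of
the sphere $\Lk v$ into the unit sphere of $T_{f(v)}X$ that takes
simplices to geodesic simplices. An embedding between spheres of equal
dimension is onto. So $\Lk v$ is isomorphic to a geodesic triangulation
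of the round sphere $S^{d-1}$. We use the following theorem of
K.~Adiprasito and B.~Benedetti~\cite{AdBe20}.

\smallskip
(E) {\it In each fixed dimension the number of combinatorial types of
geodesic triangulations of the round sphere with $m$ facets is at most
exponential in $m$.}

\smallskip
Thus the vertex links of all smooth triangulations of $d$-manifolds lie
in one small class.

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound follows from (E), inequality~\eqref{in1}, and
Proposition~\ref{count} with $\sigma=0$. The lower bound follows from
Propositions~\ref{many} and~\ref{smooth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{betti}]
Since $2(d-1)+d(d-3)=(d-2)(d+1)$, inequality~\eqref{in2} can be written
as
$$
(d-2)(d+1)(d+2)\,\kappa\leqslant
2N+d(d-3)(d+2)\,\beta_1+2(d-1)(d+2).
$$
So $\kappa\leqslant k+1$ for every complex counted by $T_d(N,b)$. It
remains to apply (E) and Proposition~\ref{count}.
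\end{proof}

Corollary~\ref{fixed} is obtained by taking $b=\beta_1(X)$.

\begin{proof}[Proof of Corollary~\ref{typical}]
By~\eqref{b1} and~\eqref{in1} we always have
$\beta_1\leqslant\varepsilon_dN+1$. The number $k$ in
Theorem~\ref{betti} can be rewritten as
$$
k=\varepsilon_dN-\theta\,(\varepsilon_dN-b),\qquad
\theta=\frac{d(d-3)}{(d-2)(d+1)}>0.
$$
For $b=\varepsilon_dN-aN/\log N$, Theorems~\ref{main} and~\ref{betti}
give $T_d(N,b)/T_d(N)\leqslant(C/c)^Ne^{-\theta aN}$. This is at most
$2^{-N}$ if the constant $a$ is large enough.
\end{proof}

\subsection{Arbitrary triangulations}
\begin{propos}\label{sandwich}
For $1\leqslant m<d$ we have
\begin{align*}
\max\left(\varepsilon_d,\frac{\sigma_m}{d-m+1}\right)
&\leqslant\alpha_d\leqslant\varepsilon_d+(d+1)\sigma_{d-1},\\
\max\left(\frac1{2d},\sigma_m^{\col}\right)
&\leqslant\alpha_d^{\col}\leqslant\frac1{2d}+(d+1)\sigma_{d-1}^{\col}.
\end{align*}
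\end{propos}
\begin{proof}
For any $\sigma>\sigma_{d-1}$ the class of all combinatorial
$(d-1)$-spheres satisfies the hypothesis of Proposition~\ref{count}
with a suitable $A$. Together with~\eqref{in1} this gives the upper
bound for $\alpha_d$. The upper bound for $\alpha_d^{\col}$ follows in
the same way from Proposition~\ref{colour}. The lower bounds
$\varepsilon_d$ and $1/(2d)$ were proved in \S 4.

Let $L$ be a combinatorial $m$-sphere with $N$ facets. Its join with
the boundary of a $(d-m)$-simplex is a combinatorial $d$-sphere with
$(d-m+1)N$ facets. The sphere $L$ is the link of one of the $O(N)$
faces of the join. Hence $\alpha_d\geqslant\sigma_m/(d-m+1)$.

Now let $L$ be a coloured $m$-sphere. Fix a colour $i$ and take the
suspension of $L$ with poles $p$ and $p'$. For each vertex $v$ of
colour $i$ regard the path $pvp'$ as a single edge. Then the suspension
of each facet of $L$ becomes a single simplex. Paint $p$ in colour $i$
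and $p'$ in a new colour. We obtain a coloured $(m+1)$-sphere with the
same number of facets as $L$, and the link of $p'$ in it is $L$. Thus
$\sigma_m^{\col}\leqslant\sigma_{m+1}^{\col}$, and so
$\sigma_m^{\col}\leqslant\alpha_d^{\col}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equiv}]
The barycentric subdivision of a cell $m$-sphere is a combinatorial
sphere. It is also a coloured sphere, the colour of a vertex being the
dimension of the corresponding cell. It has $(m+1)!$ times as many
facets, and together with this colouring it determines the original
cell sphere. Since there are at most $(m+1)!$ colourings, it follows
that $\sigma_m=0$ if and only if $\sigma_m^{\col}=0$.

By Proposition~\ref{sandwich}, assertion~1) therefore implies~2)
and~4). Clearly 2) implies~3), and 4) implies~5). Finally, suppose that
$\sigma_m>0$ for some $m$. Then Proposition~\ref{sandwich} gives
$\liminf d\,\alpha_d\geqslant\sigma_m>0$ and
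$\liminf\alpha_d^{\col}\geqslant\sigma_m^{\col}>0$. So each of~3)
and~5) implies~1).
\end{proof}

\begin{remark}
For a single dimension $d$, the equalities $\alpha_d=\varepsilon_d$ and
$\alpha_d^{\col}=1/(2d)$ already follow from $\sigma_{d-1}=0$. In the
opposite direction, if $\sigma_m>0$ for some $m$, then for all large
$d$ the exponent for all combinatorial $d$-manifolds is strictly
greater than the exponent for smooth triangulations.
\end{remark}

\end{document}
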